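\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}

\title{Smooth Along Enough Leaves:\\ Journ\'e's Lemma for Any Number of Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Journ\'e's lemma says that a function which is uniformly smooth along two transverse continuous foliations is smooth.
We prove it for any finite number of foliations whose tangent spaces span.
There is no loss of H\"older regularity, and we assume neither joint integrability nor absolute continuity.
We then allow the tangent spaces not to span.
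If they are $\beta$-H\"older, if points at distance $d$ can be joined along leaves by a path of length $O(d^\theta)$, and if $\beta+\theta>1$, then a function which is uniformly $C^\infty$ along the leaves is $C^\infty$.
Our point of view resembles that of Stacey's comparison of smooth spaces: the leaves serve only as a supply of test curves, and we compute the functionals that these curves determine.
\end{abstract}

\section{Introduction}
\label{sec:intro}

This paper asks how few curves are needed to tell whether a function is smooth.
Boman \cite{Bom} showed that all the smooth curves together are enough, and Fr\"olicher \cite{Fro} turned this into a definition.
The same idea organises Stacey's comparison of categories of smooth spaces \cite{Sta}.
A family of test curves determines the functionals that are smooth along it, and these in turn determine a larger, \emph{saturated}, family of curves.
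Quite different families can have the same saturation.
In \cite[\S7]{Sta}, for instance, the plane curves which run along a given one are discarded, and the standard functionals are recovered all the same.

In dynamics the test curves are not ours to choose.
A conjugacy, or a solution of a cohomological equation, is typically shown to be smooth along the leaves of certain invariant foliations.
Each leaf is smooth, but the leaves vary only continuously, or H\"older continuously, from point to point, so they cannot be straightened by a smooth chart.
The standard way to finish is Journ\'e's lemma \cite{Jou}: for \emph{two} transverse foliations, uniform smoothness along the leaves implies smoothness.

Journ\'e's proof interpolates on the grid in which the leaves of one foliation meet those of the other.
Three families of curves in $\R^3$ need not form any grid.
The results available for more than two foliations therefore assume something extra, either joint integrability or absolute continuity with regular Jacobians.
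When the tangent spaces do not span, the available result assumes that the foliations are themselves smooth.
This leaves two questions, and I know of no published answer to either.
\begin{enumerate}
\item Does Journ\'e's lemma hold, with no extra hypothesis, for three or more foliations?
\item For foliations that are not smooth, must the leaves span, or is it enough that one can travel along them between nearby points?
\end{enumerate}

The answer to the first is yes (Theorem~\ref{thm:A}).
It holds in the class $C^\infty$ and, without loss of derivatives, in each class $C^{k,\alpha}$ with $k\ge1$ and $0<\alpha<1$.

The answer to the second is that travelling is enough if it is sufficiently efficient (Theorem~\ref{thm:B}).
We need $\beta+\theta>1$, where $\beta$ is the H\"older exponent of the tangent spaces and points at distance $d$ are joined by leafwise paths of length $O(d^\theta)$.
Some quantitative hypothesis is necessary, but I do not know whether this one is the best possible.
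Table~\ref{tab:summary} sets the two answers beside the earlier results.

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
\hline
Foliations & Extra hypothesis & Class & Source \\
\hline
two, transverse & none & $C^{k,\alpha}$, $C^\infty$ & \cite{Jou} \\
any number, spanning & absolute continuity, regular Jacobians & $C^\infty$ & \cite{LMM,RT} \\
any number, spanning & none & $C^{k,\alpha}$, $C^\infty$ & Theorem~\ref{thm:A} \\
not spanning & smooth, bracket generating & $C^\infty$ & \cite{KS} \\
not spanning & H\"older, with $\beta+\theta>1$ & $C^\infty$ & Theorem~\ref{thm:B} \\
\hline
\end{tabular}
\caption{When smoothness along the leaves implies smoothness}
\label{tab:summary}
\end{table}

\medskip

Here is the route that we shall take.
Section~\ref{sec:defs} recalls the definitions and what was known about them.
In Section~\ref{sec:setting} we forget the foliations and keep only the test curves.
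This change of view resembles the use of test curves in \cite{Sta}.
It matters because a family of curves still makes sense after it has been magnified or used to carry other points along, and neither operation needs a grid.

Section~\ref{sec:span} treats curves that span.
Under magnification they tend to the coordinate lines, whose functionals are easy to describe.
To get back from the limit we use the compactness method of Schauder theory, in the form due to Caffarelli \cite{Caf}; see also Simon \cite{Sim}.

Section~\ref{sec:nonspan} treats curves that do not span.
We carry a small cluster of interpolation nodes along the curves, and show that the interpolation error hardly changes.
The use of interpolation goes back to Journ\'e, and the idea of trading a translation for a longer journey along the given directions goes back to H\"ormander \cite{Hor}.

In Section~\ref{sec:back} we return to foliations and give an application to partially hyperbolic systems.
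Section~\ref{sec:limits} contains examples showing what the hypotheses allow and why they are there.
Section~\ref{sec:sat} removes the word ``uniformly'' from the first answer, which turns it into a statement about Fr\"olicher structures.
Section~\ref{sec:loose} lists what we have not done.

\medskip

A finite exponent $s$ will always be $s=k+\alpha$ with $k\ge1$ an integer and $0<\alpha<1$.
We write $C^s$ for $C^{k,\alpha}$, and $[\psi]_s$ for the $\alpha$-H\"older seminorm of the $k$th derivative of a function $\psi$ of one variable.
``Bounded in $C^\infty$'' means bounded in each $C^m$.
The closed ball of radius $r$ about the origin of $\R^n$ is $B_r$.

\section{Smoothness Along Leaves}
\label{sec:defs}

Throughout, $M$ is a smooth $n$-manifold with a Riemannian metric, and $s$ is finite or $\infty$.

\begin{defn}[{see \cite{HPS,Jou}}]
\label{def:fol}
A continuous foliation $\F$ of $M$, of dimension $l$, has \emph{uniformly $C^s$ leaves} if near each point there are smooth coordinates in $\R^l\times\R^{n-l}$ and a foliation chart of the form
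\[
 \Gamma(u,v)=\big(u,H(u,v)\big),
\]
whose plaques are the sets $v=\mathrm{const}$, such that $\partial_uH$ is continuous and the maps $H(\cdot,v)$ are bounded in $C^s$.

A function $f\colon M\to\R$ is \emph{uniformly $C^s$ along $\F$} if such charts can be chosen so that the functions $f\Gamma(\cdot,v)$ are bounded in $C^s$.
\end{defn}

\begin{defn}[{after Katok and Kononenko \cite{KK}}]
Let $0<\theta\le1$.
Foliations $\F_1,\dots,\F_q$ are \emph{$\theta$-accessible} if each point of $M$ has a neighbourhood and a constant $C$ with the following property.
Any two points $x,y$ of the neighbourhood are joined by finitely many $C^1$ arcs, each running in a leaf of some $\F_i$, of total length at most $C\,d(x,y)^\theta$.
\end{defn}

We place no bound on the number of arcs.

\begin{remark}
\begin{enumerate}
\item Journ\'e's theorem \cite{Jou} is that if $TM=T\F_1\oplus T\F_2$, both foliations have uniformly $C^s$ leaves, and $f$ is uniformly $C^s$ along both, then $f$ is $C^s$.
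Ni\c{t}ic\u{a} and T\"or\"ok \cite{NT} extended it to other moduli of continuity, again for two foliations.
It can be applied repeatedly to more foliations only if their successive sums integrate to foliations with uniformly $C^s$ leaves.

\item The method of de la Llave, Marco, and Moriy\'on \cite{LMM} integrates by parts along the leaves.
It was developed for any number of foliations by Rauch and Taylor \cite{RT}; see also \cite{FKS}.
It needs the foliations to be absolutely continuous, with Jacobians that are smooth along the leaves.
Invariant foliations need not be absolutely continuous \cite{SW}.

\item Katok and Spatzier \cite{KS} treat smooth plane fields which generate the tangent bundle under brackets, with constant ranks, by means of subelliptic estimates.

\item The methods in the last two items also apply when the leafwise derivatives of $f$ are, say, only square integrable.
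We shall always assume that they are bounded, as Journ\'e does.
\end{enumerate}
\end{remark}

\section{A Common Setting}
\label{sec:setting}

Our problem is local, so we work in $\R^n$.

\begin{defn}
A \emph{field of curves} on an open set $U\subseteq\R^n$ is a map $U\times[-a,a]\to\R^n$, written $(x,t)\mapsto\gamma_x(t)$, such that $\gamma_x(0)=x$ and both $\gamma_x(t)$ and $\dot\gamma_x(t)$ are continuous in $(x,t)$.
A \emph{test family} is a collection $\{\gamma^i\}$ of such fields with the same $U$ and $a>0$.

The family is \emph{uniformly $C^s$} if the curves $\gamma^i_x$ are bounded in $C^s$.
A function $f$, defined on an open set containing all these curves, is \emph{uniformly $C^s$ along the family} if the functions $f\gamma^i_x$ are bounded in $C^s$.

A \emph{chain} is a sequence $x_0,\dots,x_L$ in $U$ with $x_l=\gamma^{i_l}_{x_{l-1}}(t_l)$.
Its \emph{length} is $\sum|t_l|$.
\end{defn}

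The curves of one field are allowed to cross.
A function which is uniformly $C^s$ along a test family is bounded on $U$, but we do not assume that it is continuous.

We shall use two classical facts; for the first see \cite{Kra}.
Write $\Delta_hf(x)=f(x+h)-f(x)$.

\begin{description}
\item[Differences.]
Let $\sigma>0$ be a non-integer and $m>\sigma$ an integer.
Suppose that $f$ is continuous near $p$, and that $|\Delta_h^mf(x)|\le C|h|^\sigma$ for all $x$ near $p$ and all small $h$.
Then $f$ is $C^\sigma$ near $p$.

\item[The Landau--Kolmogorov inequality.]
For $\psi\in C^N[-1,1]$ and $0\le j\le N$,
\begin{equation}
\label{eq:LK}
 \|\psi^{(j)}\|_\infty\le C_N\,\|\psi\|_\infty^{1-j/N}\,\|\psi\|_{C^N}^{j/N}.
\end{equation}
\end{description}

\section{Curves that Span}
\label{sec:span}

\begin{proposition}
\label{prop:span}
Let $s$ be finite.
Let $\gamma^1,\dots,\gamma^n$ be a uniformly $C^s$ test family near $p\in\R^n$ for which the vectors $\dot\gamma^i_p(0)$ are linearly independent.
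Any function which is uniformly $C^s$ along this family is $C^s$ near $p$.
\end{proposition}

We begin with families that are close to the coordinate lines.
Say that continuous maps $c^1,\dots,c^n\colon B_1\times[-1,1]\to\R^n$ are \emph{$\eta$-straight} if
\[
 |c^i_x(t)-x-te_i|\le\eta\qquad\text{for all }i,x,t.
\]

\begin{lemma}
\label{lem:join}
Let the $c^i$ be $\eta$-straight with $\eta\le1/(8n)$, and let $x,y\in B_{1/4}$.
There is $t\in\R^n$ with $|t|\le|x-y|+n\eta$ such that, starting from $x$ and following $c^1$ for time $t_1$, then $c^2$ for time $t_2$, and so on, we arrive at $y$.
\end{lemma}

\begin{proof}
Put $R=|x-y|+n\eta\le5/8$.
For $|t|\le R$, each intermediate point has norm at most $\frac14+\frac58+\frac18=1$.
So the endpoint $E(t)$ is defined, is continuous in $t$, and satisfies $|E(t)-x-t|\le n\eta$.
The map $t\mapsto t-E(t)+y$ therefore sends $B_R$ to itself.
By Brouwer's theorem it has a fixed point, and there $E(t)=y$.
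\end{proof}

Along the coordinate lines themselves, the functions with $[\,\cdot\,]_s=0$ are polynomials.
The next lemma is a stable version of this.

\begin{lemma}
\label{lem:step}
There are $\lambda\in(0,1)$, $\eta>0$, and $K$, depending only on $n$ and $s$, with the following property.
Let the $c^i$ be $\eta$-straight.
Let $g\colon B_3\to[-1,1]$ be such that each $gc^i_x$ is $C^s$, with $[gc^i_x]_s\le\eta$.
Then there is a polynomial $P$ of degree at most $k$, with coefficients bounded by $K$, such that $|g-P|\le\lambda^s$ on $B_{3\lambda}$.
\end{lemma}

\begin{proof}
Let $Q\subseteq B_{1/4}$ be a closed cube about the origin with edges parallel to the axes.
The polynomials of degree at most $k$ \emph{in each variable} form a finite dimensional space.
So there is $K$ such that, if $u$ is one of them and $|u|\le1$ on $Q$, then its Taylor polynomial $P$ of total degree $k$ at $0$ has coefficients bounded by $K$ and satisfies $|u(x)-P(x)|\le K|x|^{k+1}$ on $Q$.
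As $s<k+1$, we can fix $\lambda$ with
\[
 B_{3\lambda}\subseteq Q,\qquad K(3\lambda)^{k+1}\le\tfrac12\lambda^s.
\]

Suppose that no $\eta$ works, and take counterexamples $g_j$, $c^i_j$ with $\eta_j\to0$.
The functions $g_jc^i_{j,x}$ on $[-1,1]$ are bounded by $1$ and have bounded seminorms $[\,\cdot\,]_s$.
Since $k\ge1$, they have a common Lipschitz constant $L$.
By Lemma~\ref{lem:join},
\[
 |g_j(x)-g_j(y)|\le L\sqrt n\,\big(|x-y|+n\eta_j\big)\qquad(x,y\in Q).
\]
The usual proof of the Arzel\`a--Ascoli theorem now gives a subsequence which converges uniformly on $Q$ to a Lipschitz function $u$, with $|u|\le1$.

Let $x$ and $x+te_i$ lie in the interior of $Q$.
Then $g_j(c^i_{j,x}(t))\to u(x+te_i)$.
On the other hand, $g_jc^i_{j,x}$ is within $\eta_j$ of its Taylor polynomial of degree $k$.
Hence $u$ is a polynomial of degree at most $k$ on each segment parallel to an axis.
Lagrange interpolation in one variable after another shows that $u$ is a polynomial of degree at most $k$ in each variable.

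Let $P$ be its Taylor polynomial of total degree $k$.
Then $|u-P|\le\frac12\lambda^s$ on $B_{3\lambda}$, and so $|g_j-P|\le\lambda^s$ there for large $j$.
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:span}]
After an affine change of coordinates, $p=0$ and $\dot\gamma^i_0(0)=e_i$.
Let $f$ be the function, and let $A$ bound the $C^s$ norms of the $f\gamma^i_x$.
For small $\xi$ and $r>0$, magnify the family about $\xi$ by putting
\begin{equation}
\label{eq:magnify}
 c^i_x(t)=\frac{\gamma^i_{\xi+rx}(rt)-\xi}{r}
 =x+\int_0^t\dot\gamma^i_{\xi+rx}(r\tau)\,d\tau .
\end{equation}
Take $\lambda$, $\eta$, and $K$ from Lemma~\ref{lem:step}.
By continuity of the $\dot\gamma^i$, there is $r_0\le1$ such that the $c^i$ are $\eta$-straight whenever $|\xi|\le r_0$ and $r\le r_0$.

As the curves are bounded in $C^s$, there is a constant $C_1$ with the following property.
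If $|\xi|\le1$, and $P$ is a polynomial in $x-\xi$ of degree at most $k$ with coefficients bounded by $b$, then $[P\gamma^i_x]_s\le C_1b$.
Decrease $r_0$ until $B_{4r_0}\subseteq U$ and
\[
 \frac{C_1Kr_0^\alpha}{1-\lambda^\alpha}\le\frac\eta2,
\]
and then put $N=\max(Ar_0^{-s},\,2A/\eta)$ and $r_j=\lambda^jr_0$.

Fix $\xi\in B_{r_0}$.
We construct polynomials $P_j$ in $x-\xi$, of degree at most $k$, such that
\begin{enumerate}
\item $|f-P_j|\le Nr_j^s$ on $\xi+B_{3r_j}$, and
\item the coefficients of $P_j$ are bounded by $KN\sum_{l<j}r_l^\alpha$.
\end{enumerate}
We start with $P_0=0$.
Given $P_j$, put
\[
 g(x)=\frac{(f-P_j)(\xi+r_jx)}{Nr_j^s},
\]
and let the $c^i$ be given by \eqref{eq:magnify} with $r=r_j$.
Then $|g|\le1$ on $B_3$.
Rescaling time by $r_j$ multiplies $[\,\cdot\,]_s$ by $r_j^s$, so
\[
 [gc^i_x]_s\le\frac{[(f-P_j)\gamma^i_{\xi+r_jx}]_s}{N}
 \le\frac AN+\frac{C_1Kr_0^\alpha}{1-\lambda^\alpha}\le\eta .
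\]
Let $P$ be the polynomial provided by Lemma~\ref{lem:step}, and define
\[
 P_{j+1}(x)=P_j(x)+Nr_j^s\,P\big((x-\xi)/r_j\big).
\]
This satisfies the first condition.
It satisfies the second because $r_j^{s-d}\le r_j^\alpha$ for $d\le k$.

The two conditions show that $f$ is continuous at $\xi$.
Given a small $h\ne0$, choose $j$ with $3r_{j+1}<(k+1)|h|\le3r_j$.
Since $\Delta_h^{k+1}P_j=0$, we have
\[
 |\Delta_h^{k+1}f(\xi)|\le2^{k+1}Nr_j^s\le C|h|^s,
\]
with $C$ independent of $\xi\in B_{r_0}$.
Hence $f$ is $C^s$ near $0$.
\end{proof}

\section{Curves that Do Not Span}
\label{sec:nonspan}

If the curves do not span then their magnifications, in the limit, see only some of the directions.
So we need a different argument.

\begin{proposition}
\label{prop:nonspan}
Let $0<\beta,\theta\le1$ with $\beta+\theta>1$.
Let $\{\gamma^i\}$ be a uniformly $C^\infty$ test family on $U$ satisfying the following conditions.
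\begin{enumerate}
\item The curves $\gamma^i_x$ are integral curves of vector fields $V^i$, and these are $\beta$-H\"older with a constant independent of $i$.
\item Each point of $U$ has a neighbourhood in which any two points $x,y$ are joined by a chain of length at most $C|x-y|^\theta$.
\end{enumerate}
Any function which is uniformly $C^\infty$ along this family is $C^\infty$ on $U$.
\end{proposition}

Let $f$ be such a function, and put $\mu=\beta+\theta-1>0$.
The second condition shows that $f$ is locally $\theta$-H\"older.
We shall improve its exponent by a fixed amount, over and over again.

So suppose that $f$ is locally $C^\sigma$ on $U$, where $\sigma\ge\theta/2$ is not an integer.
Let $m$ be the least integer greater than $\sigma$.
Fix $p\in U$ and a closed ball $B\subseteq U$ about $p$.
In the rest of this section, constants may depend on these choices but not on the small scale $\delta\le1$.

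\subsection{Clusters}

Choose points $y_1=0,y_2,\dots,y_D$ of $\R^n$ at which Lagrange interpolation by polynomials of degree less than $m$ is uniquely solvable.
A \emph{cluster} is a tuple $z=(z_0,z_1,\dots,z_D)$ of points of $\R^n$.
Its \emph{shape} at scale $\delta$ is the tuple $\hat z$ with $\hat z_b=(z_b-z_1)/\delta$.
For $\tau\ge0$, let $\Sigma_\tau$ be the compact convex set of shapes with
\[
 |\hat z_0|\le m+\tau,\qquad|\hat z_b-y_b|\le\tau\quad(1\le b\le D).
\]
Fix $\tau>0$ so small that interpolation at $\hat z_1,\dots,\hat z_D$ remains uniquely solvable for all $\hat z\in\Sigma_\tau$.
We call a cluster \emph{good} if its shape is in $\Sigma_\tau$, and \emph{very good} if its shape is in $\Sigma_{\tau/2}$.

For a good cluster $z$ and a function $F$, let $R(z;F)$ be the error made at $z_0$ when $F$ is interpolated at $z_1,\dots,z_D$.
Interpolation commutes with translations and dilations, so
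\begin{equation}
\label{eq:R}
 R(z;F)=F(z_0)-\sum_{b=1}^D\ell_b(\hat z)\,F(z_b),
\end{equation}
where the $\ell_b$ are fixed rational functions, smooth on a neighbourhood of $\Sigma_\tau$.
It vanishes when $F$ is a polynomial of degree less than $m$.

\begin{lemma}
\label{lem:size}
Let $z$ and $z'$ be good clusters in $B$ with $z_1=z'_1$ and $|\hat z-\hat z'|\le\nu\le1$.
Then
\[
 |R(z;f)|\le C\delta^\sigma,\qquad
 |R(z;f)-R(z';f)|\le C\delta^\sigma\nu^{\min(\sigma,1)} .
\]
\end{lemma}

\begin{proof}
We may replace $f$ by $F=f-P$, where $P$ is the Taylor polynomial of $f$ at $z_1$ of degree $m-1$.
Within distance $O(\delta)$ of $z_1$ we have $|F|\le C\delta^\sigma$, which gives the first inequality.

If $\sigma<1$ then $|F(z_b)-F(z_b')|\le C(\nu\delta)^\sigma$.
If $\sigma>1$ then $|\nabla F|\le C\delta^{\sigma-1}$ in this region, and so $|F(z_b)-F(z'_b)|\le C\nu\delta^\sigma$.
Also $|\ell_b(\hat z)-\ell_b(\hat z')|\le C\nu$.
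The second inequality now follows from \eqref{eq:R}.
\end{proof}

\subsection{Transport}

We move a cluster by moving each of its points along the same field:
\[
 z(t)=\big(\gamma^i_{z_0}(t),\dots,\gamma^i_{z_D}(t)\big).
\]
So long as $z(t)$ is good, its diameter is $O(\delta)$.
The H\"older condition on $V^i$ then gives
\begin{equation}
\label{eq:speed}
 \Big|\frac{d}{dt}\hat z_b(t)\Big|
 =\frac{|V^i(z_b(t))-V^i(z_1(t))|}{\delta}\le C_2\,\delta^{\beta-1}.
\end{equation}
Fix $c\le\min(a,1,\tau/(2C_2))$, positive and so small that test curves starting near $p$ stay in $B$ for $|t|\le c$.
Put
\[
 \rho=c\,\delta^{1-\beta}.
\]
By \eqref{eq:speed}, a very good cluster near $p$ stays good, and stays in $B$, for $|t|\le\rho$.

The next lemma is the heart of the matter.
The interpolation error is small, and it is a very smooth function of time, so its derivative must be almost as small.

\begin{lemma}
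\label{lem:transport}
If $z$ is a very good cluster near $p$ then, for $|t|\le\rho$,
\[
 \Big|\frac{d}{dt}R(z(t);f)\Big|\le C\,\delta^{\sigma+\beta-1-\mu/2}.
\]
\end{lemma}

\begin{proof}
Fix an integer $N$ with $(\sigma+1)/N\le\mu/2$.
For $t\in[-1,1]$, put
\[
 \psi(t)=\hat z(\rho t),\qquad\phi(t)=R(z(\rho t);f).
\]

The function $\psi$ takes its values in $\Sigma_\tau$, so it is bounded.
The test curves are bounded in $C^N$ and $\rho\le1$, so $\|\psi\|_{C^N}\le C\delta^{-1}$.
By \eqref{eq:LK}, $\|\psi^{(j)}\|_\infty\le C\delta^{-j/N}$ for $j\le N$.

The $j$th derivative of $\ell_b(\psi(t))$ is a sum of terms, each of which is a bounded factor times a product of derivatives of $\psi$ whose orders add up to $j$.
For $j\le N$ it is therefore at most $C\delta^{-j/N}\le C\delta^{-1}$.
The functions $f\gamma^i_{z_b}$ are bounded in $C^N$ by hypothesis.
Hence \eqref{eq:R} gives $\|\phi\|_{C^N}\le C\delta^{-1}$.

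By Lemma~\ref{lem:size}, $\|\phi\|_\infty\le C\delta^\sigma$.
A second use of \eqref{eq:LK} yields
\[
 \|\phi'\|_\infty\le C\,\delta^{\sigma(1-1/N)-1/N}\le C\,\delta^{\sigma-\mu/2}.
\]
Dividing by $\rho$ gives the result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nonspan}]
Let $x$ be near $p$, let $h\ne0$ be small, and take $\delta=|h|$.
For $0\le j\le m$, let $z^j$ be the cluster with
\[
 z^j_0=x+jh,\qquad z^j_b=x+\delta y_b\quad(1\le b\le D).
\]
Its shape lies in $\Sigma_0$.
These clusters share their interpolation nodes, and $\Delta_h^m$ annihilates the interpolating polynomial.
Thus
\begin{equation}
\label{eq:diff}
 \Delta_h^mf(x)=\sum_{j=0}^m(-1)^{m-j}\binom mj R(z^j;f).
\end{equation}
The same formula computes $\Delta^m_hf(x+h)$ from the translated clusters $z^j+h$.

Choose a chain from $x$ to $x+h$ of length at most $C\delta^\theta$.
Fix $j$, and move the whole of $z=z^j$ by the fields and times which make up this chain.
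By \eqref{eq:speed}, the total change in its shape is at most $C\delta^{\theta+\beta-1}=C\delta^\mu$.
For small $\delta$ this is less than $\tau/2$, and also $C\delta^\theta<\rho$.
So, by induction along the chain, each leg starts with a very good cluster near $p$ and lasts for less than $\rho$.

Let $z'$ be the final cluster.
Integrating Lemma~\ref{lem:transport} along the chain gives
\[
 |R(z';f)-R(z;f)|\le C\,\delta^\theta\,\delta^{\sigma+\beta-1-\mu/2}=C\,\delta^{\sigma+\mu/2}.
\]
The point $z_1=x$ follows the chain exactly, so $z'_1=x+h$.
The shapes of $z'$ and $z+h$ differ by at most $C\delta^\mu$.
Hence, by Lemma~\ref{lem:size},
\[
 |R(z+h;f)-R(z';f)|\le C\,\delta^{\sigma+\mu\min(\sigma,1)} .
\]

Put $\varepsilon=\mu\theta/2$.
Both exponents are at least $\sigma+\varepsilon$.
Adding the two estimates and using \eqref{eq:diff}, we obtain
\[
 |\Delta_h^{m+1}f(x)|\le C|h|^{\sigma+\varepsilon}.
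\]
As $\sigma+\varepsilon<m+1$, the function $f$ is $C^{\sigma'}$ near $p$ for each non-integer $\sigma'\le\sigma+\varepsilon$.
The point $p\in U$ was arbitrary, and $\varepsilon$ does not depend on $\sigma$.
Starting from $\sigma=\theta/2$ and repeating, we find that $f$ is $C^\infty$ on $U$.
\end{proof}

\section{Back to Foliations}
\label{sec:back}

Let $\Gamma$ be a chart as in Definition~\ref{def:fol}, and let $w\in\R^l$ be a unit vector.
Near the centre of the chart, define
\begin{equation}
\label{eq:fields}
 \gamma^w_x(t)=\Gamma(u+tw,v),\qquad\text{where }x=\Gamma(u,v).
\end{equation}
These fields form a uniformly $C^s$ test family.
A function which is uniformly $C^s$ along $\F$ is uniformly $C^s$ along this family.

The curves of $\gamma^w$ are integral curves of the vector field $V^w$ whose value at $x$ is the unique vector in $T_x\F$ with first component $w$.
So if the subbundle $T\F$ is locally $\beta$-H\"older then the $V^w$ are $\beta$-H\"older, uniformly in $w$.
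All these properties survive a smooth change of coordinates, after shrinking the domain.
We may therefore put the fields from several foliations into one chart.

\begin{theorem}
\label{thm:A}
Let $s=\infty$, or let $s>1$ be a non-integer.
Let $\F_1,\dots,\F_q$ be continuous foliations of $M$ with uniformly $C^s$ leaves, and suppose that $T\F_1+\dots+T\F_q=TM$.
If $f\colon M\to\R$ is uniformly $C^s$ along each $\F_i$ then $f$ is locally $C^s$.
\end{theorem}

\begin{proof}
At any point $p$, the velocities of the fields \eqref{eq:fields} span $T_pM$.
Choose $n$ of the fields whose velocities form a basis, and apply Proposition~\ref{prop:span}.
If $s=\infty$, do this for each finite exponent.
\end{proof}

\begin{theorem}
\label{thm:B}
Let $\F_1,\dots,\F_q$ be $\theta$-accessible continuous foliations of $M$ with uniformly $C^\infty$ leaves.
Suppose that their tangent bundles are locally $\beta$-H\"older, where $0<\beta\le1$ and $\beta+\theta>1$.
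If $f\colon M\to\R$ is uniformly $C^\infty$ along each $\F_i$ then $f$ is $C^\infty$.
\end{theorem}

\begin{proof}
Near a given point, take all the fields \eqref{eq:fields} for all the foliations.
A short arc in a leaf lies in a single plaque.
Its ends are therefore joined by one of these curves, in a time bounded by a constant multiple of the length of the arc.
So both conditions of Proposition~\ref{prop:nonspan} hold.
\end{proof}

Both theorems extend to continuous maps into a manifold, by taking coordinates in the target.
For smooth foliations whose tangent fields generate $TM$ with brackets of length at most $\kappa$, we may take $\beta=1$ and $\theta=1/\kappa$; see \cite{NSW}.

Here is an application to the cohomological equation.
Recall that the stable and unstable foliations of a $C^\infty$ partially hyperbolic diffeomorphism have uniformly $C^\infty$ leaves \cite{HPS}.

\begin{corollary}
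\label{cor:cohom}
Let $T$ be a $C^\infty$ partially hyperbolic diffeomorphism of a closed manifold.
Suppose that its stable and unstable bundles are $\beta$-H\"older, and that its stable and unstable foliations are $\theta$-accessible, with $\beta+\theta>1$.
If $\Phi$ is continuous and $\Phi T-\Phi$ is $C^\infty$, then $\Phi$ is $C^\infty$.
\end{corollary}

\begin{proof}
The first step is standard \cite{LMM}.
Put $\varphi=\Phi T-\Phi$.
For $y$ in the local stable leaf of $x$, uniform continuity of $\Phi$ gives
\[
 \Phi(y)-\Phi(x)=\sum_{j\ge0}\big(\varphi(T^jx)-\varphi(T^jy)\big).
\]
Along stable leaves, the derivatives of $T^j$ of each positive order decay exponentially in $j$, uniformly over the manifold.
So the series may be differentiated term by term in $y$, and $\Phi$ is uniformly $C^\infty$ along the stable foliation.
The same argument with $T^{-1}$ deals with the unstable foliation.
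Now apply Theorem~\ref{thm:B}.
\end{proof}

Wilkinson \cite{Wil} obtains $C^r$ regularity of $\Phi$ from accessibility alone, provided that $T$ satisfies a bunching condition which becomes stronger as $r$ grows.
Corollary~\ref{cor:cohom} asks for more accessibility, but has no bunching condition that depends on $r$, and does not need a centre foliation.

\section{The Limits of the Hypotheses}
\label{sec:limits}

Our first two examples use the foliations of $\R^3$ by the integral curves of
\[
 \partial_x\qquad\text{and}\qquad\partial_y+a(x)\,\partial_z,
\]
where $a$ is continuous.
All the leaves are straight lines.
Travel along the first foliation to $x_1$, along the second for time $t$, along the first to $x_2$, along the second for time $-t$, and then back to the original value of $x$.
The result is to change $z$ by $t\,(a(x_1)-a(x_2))$.

\paragraph{Very rough plane fields.}
Let $0<\beta<1$, and let $a(x)=\sum_j b^{-\beta j}\sin(b^jx)$ with $b$ large.
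This function is $\beta$-H\"older, and its oscillation on each interval of small length $r$ is at least a constant multiple of $r^\beta$; see \cite[Chapter~11]{Fal}.
A loop of length $O(r)$ can therefore change $z$ by any amount up to a constant multiple of $r^{1+\beta}$.
So the foliations are $\theta$-accessible with $\theta=1/(1+\beta)$, and
\[
 \beta+\theta=1+\frac{\beta^2}{1+\beta}>1.
\]
Thus Theorem~\ref{thm:B} applies to some non-spanning foliations with arbitrarily small H\"older exponent, for which brackets make no classical sense.

\paragraph{Accessibility without an exponent.}
Let $a(x)=\operatorname{sgn}(x)\,2^{-1/|x|}$.
This is smooth and strictly increasing.
So the foliations are smooth, and sufficiently close points are joined by leafwise paths as short as we please.
Let $\chi$ be smooth and supported in $[-1,1]$, with $\chi(0)=1$, and put
\[
 f(x,y,z)=\sum_{j\ge1}e^{-\sqrt j}\,\chi(jx)\cos(2^jz).
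\]
On the support of the $j$th term we have $2^j|a(x)|\le1$.
The $m$th derivative of that term along either foliation is therefore $O(j^me^{-\sqrt j})$, and so $f$ is uniformly $C^\infty$ along both.

However, the Fourier coefficient of $f(0,0,\cdot)$ at frequency $2^j$ is a fixed multiple of $e^{-\sqrt j}$.
This decays more slowly than any power of the frequency, so $f$ is not even H\"older.
Theorem~\ref{thm:B} thus fails at the endpoint ``$\beta=1$, $\theta=0$''.

\paragraph{Integer exponents.}
Near the origin, the familiar function $xy\log(x^2+y^2)$ has bounded pure second derivatives and an unbounded mixed one.
So Theorem~\ref{thm:A} does not extend to $C^{1,1}$, even for the coordinate foliations of the plane.

\section{More on Saturation}
\label{sec:sat}

The saturation considered in \cite{Sta} involves no uniformity: a functional has only to be smooth along each test curve separately.
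Curves confined to single leaves are not enough for this, as $xy/(x^2+y^2)$ shows.
They become enough if a curve is allowed to change leaves.

Call a smooth curve $\R\to M$ \emph{admissible} if each time outside some countable closed set has a neighbourhood which the curve maps into a single leaf of some $\F_i$.

\begin{theorem}
Let $\F_1,\dots,\F_q$ be continuous foliations of $M$ with uniformly $C^\infty$ leaves, whose tangent spaces span.
A function $f\colon M\to\R$ is $C^\infty$ if and only if $fc$ is $C^\infty$ for every admissible curve $c$.
In other words, the Fr\"olicher structure generated by the admissible curves is the standard one.
\end{theorem}

\begin{proof}
Only one direction needs proof.
We splice curves together in the manner of \cite{Bom}; see also \cite[\S12]{KM}.

Fix $p$, and choose $n$ fields $\gamma^i$ of the form \eqref{eq:fields} whose velocities at $p$ form a basis.
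Take coordinates in which $p=0$ and this basis is the standard one.
Each $f\gamma^i_x$ is smooth.
We claim that, for each $i$ and each $m\ge0$, the numbers $(f\gamma^i_x)^{(m)}(0)$ are bounded for $x$ near $p$.

Suppose not, and take $x_j\to p$ along which they tend to infinity in absolute value.
Apply Lemma~\ref{lem:join} to the magnification \eqref{eq:magnify} with $\xi=p$ and $r=4|x_j-p|$.
This joins $p$ to $x_j$ by a chain with $n$ legs, of length $O(|x_j-p|)$.
After passing to a subsequence, we may assume that this length is at most $2^{-j}$ and that
\[
 |(f\gamma^i_{x_j})^{(m)}(0)|\ge2^{j^2}.
\]

Take consecutive intervals $I_j$ of length $j^{-2}$, and divide each into $2n+1$ equal pieces.
On the first $n$ pieces, let $c$ follow the legs from $p$ to $x_j$.
On the last $n$, let it retrace them.
On the middle piece, let $c=\gamma^i_{x_j}(2^{-j}\zeta)$.
Here we identify each piece affinely with $[-\frac12,\frac12]$, and parametrise each leg using one fixed smooth step function which is constant near the ends.
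The function $\zeta$ is a fixed smooth function with values in $[-a,a]$, vanishing near the ends and equal to the identity near $0$.
Outside the $I_j$, put $c=p$.

For each $l$, the $C^l$ norm of $c-p$ on $I_j$ is $O(2^{-j}j^{2l})$.
So $c$ is smooth, and it is admissible.
But at the midpoint of $I_j$ we have $|(fc)^{(m)}|\ge2^{j^2-jm}$.
These midpoints lie in a bounded interval, which contradicts the smoothness of $fc$.
This proves the claim.

The fields \eqref{eq:fields} are local flows.
Hence the claim bounds $(f\gamma^i_x)^{(m)}(t)$ for all $x$ near $p$ and all small $t$.
So for each finite $s$, after shrinking $U$ and $a$, the function $f$ is uniformly $C^s$ along the family.
By Proposition~\ref{prop:span} it is $C^s$ near $p$.
As $p$ and $s$ were arbitrary, $f$ is $C^\infty$.
\end{proof}

\section{Loose Ends}
\label{sec:loose}

The first question of the introduction is now settled in the classes that Journ\'e considered.
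The second is settled when $\beta+\theta>1$.
Our proof uses this inequality to ensure that a cluster keeps its shape for the duration of its journey.
I do not know whether there is a counterexample in which $\beta$ and $\theta$ are both positive and $\beta+\theta\le1$.
Nor does Corollary~\ref{cor:cohom} remove the bunching condition from Wilkinson's theorem in general, since accessibility in her sense does not require nearby points to be joined by short paths.

Finally, one may ask for real analytic versions; for Anosov systems see de la Llave \cite{Lla}.
Our arguments do not supply them.
The neighbourhood in Section~\ref{sec:span} shrinks as $s$ grows, and each step in Section~\ref{sec:nonspan} calls on many more leafwise derivatives than it gains.

\end{document}
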